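\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oG}{\overline{\Gamma}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ho}{H}

\begin{document}

\title[A growth gap in exact symplectic manifolds]{A growth gap via Liouville flux in exact symplectic manifolds}
\author{Claude}
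\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $\varphi\neq\id$ is a compactly supported symplectomorphism of an exact symplectic manifold, then the uniform norm of $d\varphi^m$ grows on average at least like $m^{1/2-\eps}$ for every $\eps>0$. Nothing is assumed about the mapping class of $\varphi$ or about the manifold at infinity. We also obtain polynomial growth in $L^p$ for all $p>1$, and an inequality between the growth of the differential and the growth of volumes. The proof uses no Floer theory. It rests on an estimate for the flux of an almost invariant Liouville vector field near the boundary of the support.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\omega)$ be a connected \emph{exact} symplectic manifold of dimension $2n$ without boundary, and let $\Symp^c(M)$ be its group of compactly supported smooth symplectomorphisms. Fix a Riemannian metric compatible with $\omega$. The \emph{growth sequence} and the \emph{growth exponent} of $\varphi\in\Symp^c(M)$ are
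$$
\Gamma_m(\varphi)=\max_{x\in M}\|d_x\varphi^m\|,\qquad
\alpha(\varphi)=\limsup_{m\to\infty}\frac{\log\Gamma_m(\varphi)}{\log m}\in[0,\infty].
$$
A closely related invariant is the \emph{slow volume growth}
$$
s_i(\varphi)=\sup_{\Delta}\,\liminf_{m\to\infty}\frac{\log\vol(\varphi^m(\Delta))}{\log m},
$$
where $\Delta$ runs over the embedded $i$-dimensional cubes. Note that $s_i(\varphi)\le i\,\alpha(\varphi)$.

How slowly can the iterates of a nontrivial map grow? For diffeomorphisms this question goes back to D'Ambra--Gromov \cite{DG}. Polterovich \cite{Pol} discovered that symplectic topology imposes lower bounds which depend only on the manifold. His results concern the identity component of the symplectomorphism group of a closed manifold with $\pi_2=0$. Frauenfelder--Schlenk \cite{FS04} proved that $s_1(\varphi)\ge1$ for all $\varphi\ne\id$ in the identity component of $\Symp^c(M)$, provided that the exact manifold $M$ is convex at infinity or geometrically bounded.

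The other components have been studied one family at a time. The bound $s_n\ge1$ was obtained for twists on certain cotangent bundles in \cite{FS05}, for fibered twists on a class of Liouville domains by Kim--Kwon--Lee \cite{KKL}, and for fibered twists on a class of Brieskorn Milnor fibers by Kim--Kwon \cite{KK23}. Exponential growth is known for certain products of Dehn twists \cite{GWX,KK26}. Each of these results relies on Floer-theoretic information about the mapping class in question. They give a bound on the whole of $\Symp^c(M)$ when the mapping class group is known, as for $T^*S^2$ in \cite{FS04}, but that group is rarely understood.

Our main result is a lower bound which holds on the whole group, for every exact symplectic manifold.

\begin{theorem}\label{thm:main}
Let $(M,\omega)$ be a connected exact symplectic manifold and let $\varphi\in\Symp^c(M)\setminus\{\id\}$. For every $\eps>0$ there is $c>0$ such that
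$$
\frac1m\sum_{j=0}^{m-1}\Gamma_j(\varphi)\ \ge\ c\,m^{\frac12-\eps}\qquad\text{for all }m\ge1.
$$
In particular, either $\varphi=\id$ or $\alpha(\varphi)\ge\frac12$ for each $\varphi\in\Symp^c(M)$.
\end{theorem}

To our knowledge, no positive lower bound for $\alpha$ was known in this generality, even for completed Liouville domains. The theorem applies to all Dehn twists, fibered twists and singularity monodromies, and to their products. It applies equally to mapping classes about which Floer homology says nothing, and to Hamiltonian diffeomorphisms of exact manifolds with no control at infinity. The exponent does not depend on the dimension, whereas $s_n\ge1$ by itself only gives $\alpha\ge 1/n$.

Some hypothesis on the support is needed, as rotations of $\mathbb{C}^n$ show. On the closed $2$-torus there are area-preserving maps with arbitrarily slow unbounded growth \cite{Bor}. For compactly supported diffeomorphisms of a ball, the growth can be arbitrarily slow along a subsequence \cite{PS}.

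The growth in Theorem~\ref{thm:main} can also be detected by integral norms. Choose a compact connected submanifold $W\subset M$ of codimension zero whose interior contains $\supp\varphi$. Since $\omega$ is exact, $\p W\neq\emptyset$. For $1\le p\le\infty$ put
$$
\Gamma_{m,p}=\|d\varphi^m\|_{L^p(W)},\qquad \oG_{m,p}=\frac1m\sum_{j=0}^{m-1}\Gamma_{j,p},
$$
so that $\Gamma_{m,\infty}=\Gamma_m(\varphi)$.

\begin{theorem}\label{thm:Lp}
Let $\varphi\in\Symp^c(M)\setminus\{\id\}$ and $1<p<\infty$. For every $\eps>0$ there is $c>0$ such that
$$
\oG_{m,p}\ \ge\ c\,m^{\frac{p-1}{3p-1}-\eps}\qquad\text{for all }m\ge1.
$$
\end{theorem}

The endpoint $p=1$ is related to volumes. Cover $W$ by finitely many closed coordinate cubes, and let $v_i(m)$ be the supremum of $\vol(\varphi^m(\Delta))$ over the $i$-dimensional coordinate slices $\Delta$ of these cubes. The next result says that a growth exponent below one forces volumes to grow in every intermediate dimension.

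\begin{theorem}\label{thm:volume}
Let $\varphi\in\Symp^c(M)\setminus\{\id\}$. For every $1\le i\le 2n-1$,
$$
\alpha(\varphi)+\liminf_{m\to\infty}\frac{\log v_i(m)}{\log m}\ \ge\ 1 .
$$
\end{theorem}

\begin{remark}\label{rem:limits}
Every $M$ carries compactly supported Hamiltonian diffeomorphisms with $\alpha=1$, see \cite[1.4.C]{Pol}. The optimal exponent in Theorem~\ref{thm:main} therefore lies between $\frac12$ and $1$, and we do not determine it. Moreover, Theorem~\ref{thm:main} bounds averages and not each individual $\Gamma_m$, and the slice realizing $v_i(m)$ may depend on $m$. Thus our results do not imply the sharp bounds on $s_1$ and $s_n$ quoted above in the components where those are known.
\end{remark}

We now describe the method. Suppose that $\lambda$ is a primitive of $\omega$ on $W$ with
\begin{equation}\label{eq:action}
\varphi^*\lambda-\lambda=df,\qquad f=0\text{ near }\p W .
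\end{equation}
If there is no such primitive, linear growth follows for homological reasons. The \emph{action function} $f$ is the basic tool in \cite{Pol,FS04}; see also \cite{GK}. Replacing $\lambda$ by $\lambda+du$ replaces $f$ by
$$
f_u=f+u\circ\varphi-u .
$$
Polterovich's argument uses Floer homology to find two fixed points with different actions, which prevents $f_u$ from being uniformly small. No such fixed points are known for a general mapping class. We prove instead that $f_u$ can be small only if $du$ is large.

Put $\gamma=1$ if $d_x\varphi$ has bounded powers at every fixed point $x$ of $\varphi$, and $\gamma=\frac12$ otherwise. Write $p'$ for the exponent conjugate to $p$.

\begin{theorem}\label{thm:flux}
Let $\varphi\ne\id$ satisfy \eqref{eq:action}, let $1<p\le\infty$, and let $q>p'/\gamma$. Then there is $c>0$ such that
$$
\|f_u\|_{L^1(W)}\,\big(1+\|du\|_{L^p(W)}\big)^{q}\ \ge\ c\qquad\text{for all }u\in C^\infty(W).
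$$
\end{theorem}

The other three theorems follow by applying this inequality to the average of the primitives $(\varphi^j)^*\lambda$ over $0\le j<m$.

Behind Theorem~\ref{thm:flux} is a familiar observation. If $f_u=0$, then $\varphi$ commutes with the Liouville flow of $\lambda+du$. This flow expands volume, so it carries almost every point out of the support, and hence $\varphi=\id$. When $f_u$ is merely small we have no control over the flow, and we work with the flux of the Liouville vector field $Z$ instead.

Near the boundary of its support, $\varphi$ agrees to high order with the time-one map of an autonomous Hamiltonian $g$. After averaging over unit time, $Zg$ is close to $g+f_u$. Consequently, little flux crosses the levels $g=\pm t$ when $t$ is small but much larger than $f_u$. The volume created by $Z$ inside the support must then leave through the band $\{|g|\le t\}$. This band is thin where it enters the region in which the approximation is valid, so $Z$ has to be large there.

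The approximation of a map close to the identity by a flow is classical; see Takens \cite{Tak}, Benettin--Giorgilli \cite{BG} and Gelfreich--Vieiro \cite{GV}. We need a version along an arbitrary closed set of fixed points, with an error bounded by powers of the displacement alone, and we prove it from scratch.

\subsection*{Organization of the paper}
The Hamiltonian $g$ is constructed in Section~\ref{sec:approx}. In Section~\ref{sec:flux} we estimate the volume of its energy bands and prove Theorem~\ref{thm:flux}. Theorems~\ref{thm:main}, \ref{thm:Lp} and \ref{thm:volume} are deduced in Section~\ref{sec:growth}.

Throughout, $\varphi\neq\id$ and $W$ are fixed. Functions are integrated against $\omega^n/n!$, and the Hamiltonian vector field $X$ of $g$ is defined by $\iota_X\omega=-dg$. The letters $c$ and $C$ denote positive constants which may change from line to line.

\section{Hamiltonian approximation via the displacement ideal}\label{sec:approx}

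\subsection{The displacement ideal}
Consider the compact set
$$
F=\{x\in W\mid \varphi(x)=x,\ d_x\varphi=\id\}.
$$
It contains a neighborhood of $\p W$, and $F\ne W$. Let $\cR$ be the ring of germs along $F$ of smooth functions on $W$, and let $\mathfrak m$ be the ideal of germs vanishing on $F$. Every element of $1+\mathfrak m$ is a unit. Let $\cX$ and $\Omega$ be the modules of germs along $F$ of vector fields and of $1$-forms. We write $\cT$ for any one of $\cR$, $\cX$, $\Omega$. These modules are finitely generated over $\cR$, and an element of $\cT$ vanishing on $F$ lies in $\mathfrak m\cT$.

Choose an embedding $(x_1,\dots,x_d)\colon W\to\R^d$ and put
$$
v_i=x_i\circ\varphi-x_i,\qquad v=(v_1,\dots,v_d),\qquad I=(v_1,\dots,v_d)\cR .
$$
We call $I$ the \emph{displacement ideal}. Both $v_i$ and $dv_i$ vanish on $F$. The function $|v|$ is comparable to $\dist(x,\varphi(x))$. An element of $I^k\cT$ is $O(|v|^k)$ near $F$, and $d(I^k)\subset I^{k-1}\Omega$.

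By a partition of unity, membership in $I^k\cT$ can be checked in a chart around each point of $F$. In such a chart, $I$ is generated by the components of $\varphi(x)-x$, by Hadamard's lemma. Near $\p W$ we have $v=0$, so all congruences modulo $I$ are equalities there. When a family depending on $\tau\in[0,1]$ is said to lie in $I^k\cT$, its coefficients are understood to be smooth in $\tau$ as well. Its integral over $\tau$ then lies in $I^k\cT$.

For germs of maps $a,b$ which fix $F$ pointwise, we write $a\equiv_k b$ if $x_i\circ a-x_i\circ b\in I^k$ for all $i$. Hadamard's lemma in $\R^d$ then gives
\begin{equation}\label{eq:had}
w\circ a-w\circ b\in I^k\quad(w\in\cR),\qquad a^*\xi-b^*\xi\in I^{k-1}\Omega\quad(\xi\in\Omega).
\end{equation}
In particular, the relation $\equiv_k$ is preserved under composition on the left with a germ fixing $F$ pointwise.

\begin{lemma}\label{lem:flow}
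Let $k\ge1$, and let $Y_\tau\in I^k\cX$, $0\le\tau\le1$, be a time-dependent vector field. Its flow $\phi^\tau$ is defined near $F$ and is tangent to the identity along $F$. Moreover, $\phi^\tau\equiv_k\id$, and $v\circ\phi^\tau=R_\tau v$ for a smooth family of matrices $R_\tau$ over $\cR$ which equal the identity on $F$.
\end{lemma}

\begin{proof}
The first assertion holds because $Y_\tau$ and its first derivatives vanish on $F$. Write $Y_\tau=\sum_j v_jY_{j,\tau}$. The matrix $P_\tau=(Y_{j,\tau}v_i)_{ij}$ vanishes on $F$, and
$$
\frac{d}{d\tau}(v\circ\phi^\tau)=(P_\tau\circ\phi^\tau)(v\circ\phi^\tau).
$$
Take $R_\tau$ to be the fundamental solution of this linear equation. It follows that pullback by $\phi^\tau$ preserves $I^k$. Hence $x_i\circ\phi^\tau-x_i=\int_0^\tau(Y_\sigma x_i)\circ\phi^\sigma\,d\sigma$ lies in $I^k$.
\end{proof}

\subsection{Time averages}
For an autonomous $Y\in I\cX$ with flow $\phi_Y^\tau$, define
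$$
A_Y\colon\cT\to\cT,\qquad A_Y\xi=\int_0^1(\phi_Y^\tau)^*\xi\,d\tau .
$$
By Lemma~\ref{lem:flow}, $A_Y$ preserves each $I^k\cT$. On functions it commutes with $d$.

\begin{lemma}\label{lem:average}
For every $k\ge0$, the operator $A_Y$ induces bijections of $I^k\cT/I^{k+1}\cT$ and of $\cT/I^k\cT$.
\end{lemma}

\begin{proof}
The second assertion follows from the first by induction on $k$. Since $w\circ\phi^\tau_Y-w\in I$ for all $w\in\cR$, the map induced on $Q=I^k\cT/I^{k+1}\cT$ is $\cR$-linear. The module $Q$ has finitely many generators $e_i$, each a monomial of degree $k$ in $v$ times a generator $\xi$ of $\cT$. By Lemma~\ref{lem:flow}, both $R_\tau-1$ and $(\phi_Y^\tau)^*\xi-\xi$ vanish on $F$. Therefore
$$
A_Ye_i=e_i+\sum_jb_{ij}e_j,\qquad b_{ij}\in\mathfrak m .
$$
By the Cayley--Hamilton theorem for finitely generated modules, $A_Y$ acting on $Q$ is annihilated by the characteristic polynomial of the matrix $1+b$. The constant term $\pm\det(1+b)$ of this polynomial is a unit of $\cR$. Hence $A_Y$ is invertible on $Q$.
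\end{proof}

\begin{lemma}\label{lem:perturb}
Let $Y\in I\cX$ and $Y'\in I^k\cX$ with $k\ge2$. Then $\phi^\tau_{Y+Y'}=\phi^\tau_Y\circ h^\tau$, where $h^\tau\equiv_k\id$, and in every chart
$$
h^1(x)-x\equiv A_YY'\pmod{I^{k+1}} .
$$
\end{lemma}

\begin{proof}
The maps $h^\tau$ form the flow of $Y'_\tau=(\phi^\tau_Y)^*Y'\in I^k\cX$, so $h^\tau\equiv_k\id$ by Lemma~\ref{lem:flow}. In a chart, $h^1(x)-x=\int_0^1Y'_\tau(h^\tau(x))\,d\tau$. The components of $Y'_\tau$ are sums of monomials of degree $k$ in $v$ times smooth coefficients. By \eqref{eq:had}, composition with $h^\tau$ changes each $v_i$ and each coefficient by an element of $I^k\subset I^2$. Thus $Y'_\tau\circ h^\tau\equiv Y'_\tau$ modulo $I^{k+1}$, and we integrate over $\tau$.
\end{proof}

\subsection{The approximating Hamiltonian}
We first approximate $\varphi$ by a flow, disregarding the symplectic form.

\begin{proposition}\label{prop:log}
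For every $k\ge2$ there is $Y\in I\cX$ with $\phi_Y^1\equiv_k\varphi$.
\end{proposition}

\begin{proof}
We argue by induction on $k$.

\textbf{Step 1}: \emph{The case $k=2$.} Near $F$, write $\varphi(x)=\exp_xV(x)$ with $V\in I\cX$. The endomorphism $\nabla V$ vanishes on $F$, so we may define
$$
Y=\mu(\nabla V)\,V,\qquad\text{where }\ \mu(z)=\frac{\log(1+z)}{z}=1-\frac z2+\cdots .
$$
In a chart, put $w(x)=\varphi(x)-x$ and $\Lambda=\log(1+Dw)$. Then $V\equiv w$ modulo $I^2$ and $\nabla V\equiv Dw$ modulo $I$. Hence
$$
Y\equiv\mu(Dw)\,w\pmod{I^2},\qquad DY\equiv\mu(Dw)\,Dw=\Lambda\pmod I .
$$
The velocity $y_\tau=Y\circ\phi_Y^\tau$ has components in $I$ and satisfies $\dot y_\tau=(DY\circ\phi_Y^\tau)\,y_\tau$. Since $DY\circ\phi_Y^\tau\equiv\Lambda$ modulo $I$, Duhamel's formula gives $y_\tau\equiv e^{\tau\Lambda}Y$ modulo $I^2$. Using $\int_0^1(1+z)^\tau d\tau=1/\mu(z)$, we obtain
$$
\phi_Y^1(x)-x\equiv\Big(\int_0^1e^{\tau\Lambda}d\tau\Big)\mu(Dw)\,w=w\pmod{I^2}.
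$$

\textbf{Step 2}: \emph{From $k$ to $k+1$.} Suppose that $\phi^1_Y\equiv_k\varphi$. Then $h=(\phi_Y^1)^{-1}\circ\varphi$ satisfies $h\equiv_k\id$, so $h(x)=\exp_xE(x)$ with $E\in I^k\cX$. In a chart, $h(x)-x\equiv E$ modulo $I^{2k}$. By Lemma~\ref{lem:average} there is $Y'\in I^k\cX$ with $A_YY'\equiv E$ modulo $I^{k+1}$. Lemma~\ref{lem:perturb} now gives $h^1\equiv_{k+1}h$, and therefore $\phi^1_{Y+Y'}\equiv_{k+1}\varphi$.
\end{proof}

The following proposition is all that we shall use from this section.

\begin{proposition}\label{prop:ham}
Assume \eqref{eq:action} and let $N\ge2$. There are a function $g\in C^\infty(W)$ vanishing near $\p W$, an open neighborhood $U$ of $F$ in $W$ with $\overline U\ne W$, and $C>0$, such that the Hamiltonian vector field $X$ of $g$ and its flow $\phi^\tau$ have the following properties.
\begin{enumerate}
\item[(a)] On $U$ we have
$$
\Big|f-\int_0^1(\lambda(X)-g)\circ\phi^\tau\,d\tau\Big|\le C|X|^N .
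$$
\item[(b)] For all $u\in C^\infty(W)$ and $r>0$,
$$
\int_{U\cap\{|X|\le2r\}}|u\circ\varphi-u\circ\phi^1|\le Cr^N\|du\|_{L^1(W)} .
$$
\item[(c)] The vector field $X$ vanishes on $F$. Every zero $x\in U$ of $X$ is a fixed point of $\varphi$, and $d_x\varphi=\exp(D_xX)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $Y\in I\cX$ with $\phi_Y^1\equiv_{N+1}\varphi$. By Lemma~\ref{lem:average} there is $g\in\cR$ such that
\begin{equation}\label{eq:defg}
A_Yg\equiv A_Y(\lambda(Y))-f\pmod{I^{N+1}} .
\end{equation}
Near $\p W$ this reads $g=-f=0$. Cartan's formula and \eqref{eq:had} give
$$
dA_Y(\lambda(Y))+A_Y(\iota_Y\omega)=(\phi_Y^1)^*\lambda-\lambda\equiv df\pmod{I^N}.
$$
Together with the differential of \eqref{eq:defg}, this shows that $A_Y(\iota_Y\omega+dg)\in I^N\Omega$. Applying Lemma~\ref{lem:average} to $1$-forms, we find that $\iota_Y\omega+dg\in I^N\Omega$. In other words, $X-Y\in I^N\cX$.

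In particular $X\in I\cX$, and $\phi^\tau\equiv_N\phi_Y^\tau$ by Lemma~\ref{lem:perturb}. It follows from \eqref{eq:had} and \eqref{eq:defg} that
\begin{equation}\label{eq:cong}
\phi^1\equiv_N\varphi,\qquad A_X(\lambda(X)-g)\equiv f\pmod{I^N}.
\end{equation}
Represent the germ $g$ by a smooth function on all of $W$. It vanishes near $\p W$, so its flow is defined on $W$ for all time. Choose a small neighborhood $U$ of $F$, with $\overline U\neq W$, on which the congruences \eqref{eq:cong} hold.

We have $\dist(x,\phi^1(x))\le C|X(x)|$ by Gronwall's inequality. Hence $|v|\le C|X|+C|v|^N$ near $F$. Since $N\ge2$, we may shrink $U$ so that $|v|\le C|X|$ on $U$. Now (a) follows from \eqref{eq:cong}. So does (c), because the elements of $I^2$ vanish together with their differentials at each zero of $v$.

To prove (b), let $\tau\mapsto\sigma_\tau(x)$, $0\le\tau\le1$, be the short geodesic from $\phi^1(x)$ to $\varphi(x)$. Its speed is at most $C|X(x)|^N$. Each map $\sigma_\tau$ is tangent to the identity along $F$ and equals the identity near $\p W$. The map $(\tau,x)\mapsto(\tau,\sigma_\tau(x))$ is thus injective on the compact set $[0,1]\times F$ and is a local diffeomorphism along it. After shrinking $U$, every $\sigma_\tau$ therefore embeds $U$ in $W$ with Jacobian at least $\frac12$. The integral in (b) is then at most
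$$
Cr^N\int_0^1\Big(\int_U|du|\circ\sigma_\tau\Big)d\tau\le2Cr^N\|du\|_{L^1(W)} .\qedhere
$$
\end{proof}

\section{Flux of Liouville vector fields}\label{sec:flux}

\subsection{Energy bands}
Let $g$, $X$ and $U$ be as in Proposition~\ref{prop:ham}. We consider the bands
$$
B_t=\{x\in W\mid |g(x)|\le2t\},\qquad 0<t\le1 .
$$
They have large volume near $F$, but are thin elsewhere in $U$. Recall the number $\gamma\in\{\frac12,1\}$ from Theorem~\ref{thm:flux}.

\begin{lemma}\label{lem:band}
Let $K\subset U\setminus F$ be compact. There is $C>0$ such that for all $0<r,t\le1$,
$$
\vol\big(B_t\cap\{|X|\ge r\}\big)\le C\,\frac{t}{r^2},\qquad \vol(B_t\cap K)\le C\,t^\gamma .
$$
\end{lemma}

\begin{proof}
Extend $g$ by zero to $M$ and cover $W$ by finitely many coordinate cubes. Divide these into subcubes of side between $br/2$ and $br$, where $b>0$ is small in terms of the $C^2$-norm of $g$. If a subcube meets $\{|X|\ge r\}$, then some partial derivative of $g$ has absolute value at least $cr$ on the whole subcube. Each segment in that coordinate direction meets $B_t$ in a set of length at most $4t/(cr)$. So $B_t$ occupies a fraction at most $Ct/r^2$ of the subcube. Summing over the subcubes gives the first estimate.

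It suffices to prove the second estimate near each point $x\in K$. If $d_xg\neq0$, we use $g$ as a coordinate and obtain the bound $Ct$. Suppose that $d_xg=0$. By Proposition~\ref{prop:ham}(c), $x$ is a fixed point and $d_x\varphi=\exp(D_xX)$. Since $x\notin F$, the Hessian of $g$ at $x$ is nonzero. The Morse lemma with parameters provides coordinates in which
$$
g=\pm y_1^2+g_0(y_2,\dots,y_{2n}).
$$
Each line in the $y_1$-direction meets $B_t$ in a set of length at most $4\sqrt t$. This settles the case $\gamma=\frac12$.

If $\gamma=1$, the linear symplectic flow $\exp(\tau D_xX)$ is bounded, so it is conjugate in the symplectic group to a unitary flow. In suitable linear Darboux coordinates the Hessian is therefore $\sum_j\nu_j(p_j^2+q_j^2)$, with some $\nu_j\ne0$. It is definite on a $2$-plane, and the Morse lemma with parameters gives coordinates in which
$$
g=\pm(y_1^2+y_2^2)+g_0(y_3,\dots,y_{2n}).
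$$
Each $(y_1,y_2)$-plane meets $B_t$ in a set of area at most $4\pi t$. This completes the proof.
\end{proof}

\subsection{The flux inequality}
We now compute the flux of a Liouville vector field into a thin band around $F$.

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
Note that $q>1$. Define $\eta>0$ by
$$
\frac{\gamma}{p'}-3\eta=\frac1q ,
$$
and choose an integer $N\ge2$ with $N\eta\ge2$. Let $g$, $X$, $\phi^\tau$ and $U$ be given by Proposition~\ref{prop:ham} for this $N$. Since the flow fixes $F$, there is a smooth function $\rho\colon W\to[0,1]$ which equals $1$ near $F$ and satisfies $\phi^\tau(\supp\rho)\subset U$ for $0\le\tau\le1$. The set $K=\supp d\rho$ is a compact subset of $U\setminus F$. Fix also a smooth function $\chi\colon\R\to[0,1]$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$.

None of these choices depends on $u$. The constants below depend neither on $u$ nor on the parameter $t\in(0,1]$.

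\textbf{Step 1}: \emph{The flux identity.} Given $u\in C^\infty(W)$, put
$$
\lambda_u=\lambda+du,\qquad L=1+\|du\|_{L^p},
$$
and define $Z$ by $\iota_Z\omega=\lambda_u$. Then
$$
\operatorname{div}Z=n,\qquad Zg=\lambda_u(X),\qquad\|Z\|_{L^p}\le CL .
$$
Set $r=t^\eta$ and define the smooth functions
$$
\beta=\rho\,\chi\Big(\frac{|X|}{r}\Big),\qquad
\overline\beta=\int_0^1\beta\circ\phi^{-\tau}\,d\tau,\qquad
\psi=\chi\Big(\frac gt\Big)\,\overline\beta .
$$
The function $\psi$ takes values in $[0,1]$, equals $1$ near $\p W$, and vanishes outside $U$. The divergence theorem for $(1-\psi)Z$ gives
\begin{equation}\label{eq:fluxid}
\int_WZ\psi=n\int_W(1-\psi)\ \ge\ \kappa,\qquad\text{where }\ \kappa=n\vol(W\setminus U)>0 .
\end{equation}
The left-hand side is $J_1+J_2$, where
$$
J_1=\frac1t\int_W\chi'\Big(\frac gt\Big)\,\overline\beta\,\lambda_u(X),\qquad
J_2=\int_W\chi\Big(\frac gt\Big)\,Z\overline\beta .
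$$

\textbf{Step 2}: \emph{The flux across the energy levels.} The flow $\phi^\tau$ preserves $g$ and the volume. Hence
$$
J_1=\frac1t\int_W\chi'\Big(\frac gt\Big)\,\beta\,\Big(\int_0^1\lambda_u(X)\circ\phi^\tau\,d\tau\Big).
$$
Since $\int_0^1du(X)\circ\phi^\tau\,d\tau=u\circ\phi^1-u$, the inner integral equals $g+f_u+e$, with
$$
e=\Big(\int_0^1(\lambda(X)-g)\circ\phi^\tau\,d\tau-f\Big)+\big(u\circ\phi^1-u\circ\varphi\big).
$$
The support of $\beta$ lies in $U\cap\{|X|\le2r\}$. By Proposition~\ref{prop:ham}(a) and (b), together with H\"older's inequality,
$$
\int_W\beta\,|e|\le CLr^N\le CLt^2 .
$$
The function $(g/t)\,\chi'(g/t)$ is bounded independently of $t$, and it vanishes outside $\{0<|g|\le2t\}$. As $t\le t^{1/q}$, we conclude that
\begin{equation}\label{eq:J1}
|J_1|\le C\vol\{0<|g|\le2t\}+\frac{C}{t}\,\|f_u\|_{L^1}+CL\,t^{1/q}.
\end{equation}

\textbf{Step 3}: \emph{The flux along the band.} The differentials of $\phi^{-\tau}$, $0\le\tau\le1$, are bounded. We apply the inequalities of H\"older and Minkowski, and use once more the invariance of $g$ and of the volume. This gives
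$$
|J_2|\le\|Z\|_{L^p}\,\|\chi(g/t)\,d\overline\beta\|_{L^{p'}}\le CL\,\|d\beta\|_{L^{p'}(B_t)} .
$$
The function $|X|$ is Lipschitz, so
$$
|d\beta|\le C\,\mathbf 1_K+Cr^{-1}\,\mathbf 1_{\{|X|\ge r\}} .
$$
Lemma~\ref{lem:band} and the choice of $\eta$ now yield
\begin{equation}\label{eq:J2}
|J_2|\le CL\Big(t^{\gamma/p'}+\frac1r\Big(\frac{t}{r^2}\Big)^{1/p'}\Big)\le CL\,r^{-3}\,t^{\gamma/p'}=CL\,t^{1/q}.
\end{equation}

\textbf{Step 4}: \emph{The choice of $t$.} As $t\to0$, the sets $\{0<|g|\le2t\}$ decrease to the empty set, so their volumes tend to zero. By \eqref{eq:fluxid}, \eqref{eq:J1} and \eqref{eq:J2}, there are $t_0\in(0,1]$ and $C_0>0$, independent of $u$, such that
$$
\frac\kappa2\le C_0\Big(\frac{\|f_u\|_{L^1}}{t}+L\,t^{1/q}\Big)\qquad\text{for all }0<t\le t_0 .
$$
Put $t_1=\min\{t_0,(\kappa/4C_0)^q\}$ and take $t=t_1L^{-q}$. Then $t\le t_0$ and $C_0Lt^{1/q}\le\kappa/4$. Therefore
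$$
\|f_u\|_{L^1}\ge\frac{\kappa\,t_1}{4C_0}\,L^{-q},
$$
which is the assertion.
\end{proof}

\section{Growth of compactly supported symplectomorphisms}\label{sec:growth}

\subsection{The action function}
The singular values $\sigma_1\ge\dots\ge\sigma_{2n}$ of a linear symplectic map, with respect to compatible metrics, satisfy
\begin{equation}\label{eq:singular}
\sigma_k\,\sigma_{2n+1-k}=1 .
\end{equation}
In particular $\|d_x\varphi^m\|\ge1$, so all $\Gamma_{m,p}$ and $\oG_{m,p}$ are bounded below by a positive constant. The next lemma disposes of the maps for which \eqref{eq:action} fails. It extends the argument with the flux homomorphism in \cite{FS04} to arbitrary components.

\begin{lemma}\label{lem:exact}
Either some primitive $\lambda$ of $\omega$ on $W$ satisfies \eqref{eq:action}, or there is $c>0$ such that $\Gamma_{m,1}\ge cm$ for all $m\geq 1$.
\end{lemma}

\begin{proof}
As $\lambda$ ranges over all primitives of $\omega$ on $W$, the classes $[\varphi^*\lambda-\lambda]$ form an affine subspace of the finite-dimensional space $\Ho^1_c(\Int W;\R)$. If this subspace contains $0$, the first alternative holds.

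Otherwise some linear functional is identically $1$ on it. By Poincar\'e duality, there is then a closed $(2n-1)$-form $\zeta$ on $W$ such that $\int_W(\varphi^*\lambda-\lambda)\wedge\zeta=1$ for every primitive $\lambda$. Fix $\lambda$, apply this to the primitives $(\varphi^j)^*\lambda$ for $0\le j<m$, and sum. We obtain
$$
m=\int_W\big((\varphi^m)^*\lambda-\lambda\big)\wedge\zeta\le C\,\Gamma_{m,1}.\qedhere
$$
\end{proof}

\subsection{Averaged primitives}
Put $q_\infty=1$, and $q_p=2p/(p-1)$ for $1<p<\infty$. The following inequality holds for each individual $m$.

\begin{proposition}\label{prop:product}
Let $1<p\le\infty$ and $q>q_p$. There is $c>0$ such that
$$
\Gamma_{m,1}\cdot\big(\oG_{m,p}\big)^q\ge cm\qquad\text{for all }m\ge1 .
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:exact} we may assume \eqref{eq:action}.

Suppose first that $p=\infty$ and $\gamma=\frac12$. At some fixed point, $d_x\varphi$ has unbounded powers. It then has an eigenvalue of modulus greater than one, or a nontrivial Jordan block with an eigenvalue of modulus one. In either case $\Gamma_{j,\infty}\ge cj$ for all $j$. Hence $\oG_{m,\infty}\ge cm$, and the inequality follows.

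In all remaining cases $q>p'/\gamma$, so Theorem~\ref{thm:flux} applies. Define
$$
S_j=\sum_{i=0}^{j-1}f\circ\varphi^i,\qquad u=\frac1m\sum_{j=0}^{m-1}S_j,
$$
with $S_0=0$. Then $dS_j=(\varphi^j)^*\lambda-\lambda$ and $S_j\circ\varphi-S_j=f\circ\varphi^j-f$. Consequently,
$$
\lambda+du=\frac1m\sum_{j=0}^{m-1}(\varphi^j)^*\lambda,\qquad f_u=\frac{S_m}{m}.
$$
The first identity gives $1+\|du\|_{L^p}\le C\,\oG_{m,p}$. The function $S_m$ vanishes near $\p W\neq\emptyset$, and $W$ is connected, so the Poincar\'e inequality gives
$$
\|f_u\|_{L^1}\le\frac Cm\,\|dS_m\|_{L^1}\le\frac Cm\,\Gamma_{m,1}.
$$
Inserting these two estimates into Theorem~\ref{thm:flux} proves the proposition.
\end{proof}

\subsection{Growth of differentials and volumes}
The remaining theorems of the introduction are consequences of Proposition~\ref{prop:product}.

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
By \eqref{eq:singular}, we have $\sigma_1\cdots\sigma_i\ge\sigma_1$ for $1\le i\le2n-1$. Thus, on each coordinate cube,
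$$
\|d\varphi^m\|\le\|\Lambda^id\varphi^m\|\le C\sum_{j_1<\dots<j_i}\big|d\varphi^m(\p_{j_1})\wedge\dots\wedge d\varphi^m(\p_{j_i})\big| .
$$
Integrating and using Fubini's theorem, we get $\Gamma_{m,1}\le C\,v_i(m)$. In particular $v_i(m)$ is bounded below, and we may assume that $\alpha=\alpha(\varphi)$ is finite.

For each $\eps>0$ we have $\oG_{m,\infty}\le Cm^{\alpha+\eps}$. Proposition~\ref{prop:product} with $p=\infty$ and $q=1+\eps$ gives
$$
v_i(m)\ge c\,m^{1-(1+\eps)(\alpha+\eps)}\qquad\text{for all }m\ge1 .
$$
Letting $\eps\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:Lp}]
Let $1<p\le\infty$, $q>q_p$ and $m\ge2$. For every integer $k$ with $m/2\le k<m$ we have $\oG_{k,p}\le2\,\oG_{m,p}$. H\"older's inequality and Proposition~\ref{prop:product} give
$$
\Gamma_{k,p}\ge c\,\Gamma_{k,1}\ge c\,m\,\big(\oG_{m,p}\big)^{-q}.
$$
There are at least $m/3$ such integers $k$. Summing over them and dividing by $m$, we obtain $\oG_{m,p}\ge cm\,(\oG_{m,p})^{-q}$, that is,
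$$
\oG_{m,p}\ge c\,m^{\frac1{1+q}} .
$$
After decreasing $c$, this also holds for $m=1$. As $q$ decreases to $q_p$, the exponent tends to $\frac12$ if $p=\infty$, and to $\frac{p-1}{3p-1}$ if $p<\infty$. This proves both inequalities. Finally, if $\alpha(\varphi)<a<\frac12$, then $\oG_{m,\infty}\le Cm^a$, which contradicts the inequality for $p=\infty$.
\end{proof}

\begin{remark}
Exactness of $\omega$ was used only on $W$. Our theorems therefore hold in an arbitrary symplectic manifold, closed or not, for every nontrivial symplectomorphism with compact support in a connected open set on which $\omega$ is exact. An example is the complement of a hyperplane section in a projective manifold.
\end{remark}

\begin{remark}
A linear bound in Theorem~\ref{thm:main} would follow if $f_u$ could not be made uniformly small at all. For Hamiltonian diffeomorphisms of convex manifolds this is guaranteed by the fixed point of nonzero action used in \cite{FS04}. In our argument the loss comes from the term $J_2$: the zero level of $g$ may run from $F$ into the region where $\varphi$ is far from the identity, and flux may pass along it. We do not know whether a compactly supported symplectomorphism with $\frac12\le\alpha(\varphi)<1$ exists.
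\end{remark}

\end{document}
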